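# Small-space random-order streaming is local: a lifting theorem for bounded-degree graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Constant-query algorithms for bounded-degree graphs are known to run in constant space on random-order streams. We prove the converse for all additive graph parameters and for monotone properties closed under disjoint union. For the same problems, polylogarithmic passes and space are equivalent to polylogarithmically many queries. Both results follow from one theorem that lifts query lower bounds to random-order streaming. It also gives the tight bound of $(1/\varepsilon)^{\Theta(1/\varepsilon)}$ words for counting connected components, and a polynomial multi-pass lower bound for Max-Cut in random order.

## 1. Introduction

Czumaj, Fichtenberger, Peng and Sohler [CFPS20] call it a central open question to characterize the graph problems solvable in small space on random-order streams. Their work shows that streams can simulate property testers. We show that, for a broad class of problems, local queries can do whatever small-space streams can.

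### Models

Fix $d\ge2$. Input graphs are simple, have vertex set $[n]$, and have maximum degree at most $d$. Constants may depend on $d$.

A *query* returns the neighbours of a vertex. A *$p$-pass $K$-word algorithm* has at most $n^K$ states, with $K\ge1$, and reads the edges $p$ times in one uniformly random order. It knows $n$ and has a free random string. In both models computation is unrestricted and the success probability is $2/3$.

An **additive problem** is one of the following.

* Estimate $f(G)$ within $\pm\varepsilon n$, where $f$ is isomorphism invariant, $|f(G)|=O(|V(G)|)$, and $f(G\sqcup H)=f(G)+f(H)$. Examples are maximum cut, matching, independent set, domination number and the number of components.
* Distinguish graphs with a property $\mathcal P$ from graphs needing more than $\varepsilon n$ edge changes to acquire it. Here $\mathcal P$ is closed under subgraphs and disjoint unions and contains $K_{1,d}$. Examples are colourability, planarity and triangle-freeness.

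### Previous results

Monemizadeh, Muthukrishnan, Peng and Sohler [MMPS17] showed that $O(1)$ queries imply $O(1)$ words in one random-order pass. Extensions to unbounded degrees appear in [PS18, CFPS20, KKP22]. The lower bounds I know of concern particular problems.

* **Connected components.** Assadi and Sundaresan [AS23] proved a $2^{\Omega(1/\varepsilon)}$ bound, at $\varepsilon\approx1/\log n$. Chiplunkar, Kallaugher, Kapralov and Price [CKKP22] gave a $(1/\varepsilon)^{O(1/\varepsilon)}$-word algorithm. Their matching lower bound is for a search problem, in an order that is only almost random.
* **Max-Cut and CSPs.** Kapralov, Khanna and Sudan [KKS15] proved an $\widetilde\Omega(\sqrt n)$ bound for Max-Cut in one random-order pass. Fei, Minzer and Wang [FMW26] proved $\Omega(\sqrt n/p)$ for $p$ passes in adversarial order. They describe the agreement between query and streaming bounds for CSPs as a "phenomenological connection".

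### New results

**Theorem 1.** An additive problem is solvable with $O_\varepsilon(1)$ words in one random-order pass for every $\varepsilon>0$ if and only if it is solvable with $O_\varepsilon(1)$ queries for every $\varepsilon>0$.

**Theorem 2.** For an additive problem the following are equivalent, each being required for every fixed $\varepsilon>0$:

1. it is solvable with polylogarithmically many queries;
2. it is solvable with polylogarithmic passes and space in adversarial order;
3. it is solvable with polylogarithmic passes and space in random order.

The same holds with $n^{o(1)}$ in place of polylogarithmic.

**Corollary 3.** There are absolute constants $c,\varepsilon_0>0$ such that, for $n^{-c}\le\varepsilon\le\varepsilon_0$, estimating the number of components within $\pm\varepsilon n$ in one random-order pass needs $\min\{(1/\varepsilon)^{\Omega(1/\varepsilon)},n^c\}$ words.

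**Corollary 4.** For every $\varepsilon>0$ there is a degree bound for which distinguishing bipartite graphs from graphs with maximum cut at most $(\frac12+\varepsilon)|E|$ requires $pK\ge n^{\Omega(1)}$ in random order.

These results follow from a lifting theorem. An *explorer* starts at a uniformly random vertex and queries only vertices it has discovered. It receives neighbours in random order and sees which vertices are equal, but not their names. For distributions $\mathcal G,\mathcal H$ on $k$-vertex graphs, define:

* $\delta_q$, the largest difference in acceptance probability achieved by a $q$-query explorer;
* $\Delta_r$, the total variation distance between the isomorphism types of the radius-$r$ ball around a random vertex.

**Theorem 5 (lifting).** There is an absolute constant $c>0$, and for every $d$ a constant $C$, with the following property. Let $n\ge C$, $0<\eta\le\frac12$, and $k,p,K,1/\eta\le n^c$. Put $\ell=\lfloor(1-\eta)n/k\rfloor$. There is a random star forest $\Sigma$ of maximum degree $d$ on $n-\ell k\le2\eta n$ vertices, depending only on $n,k,d,\eta$, for which the following holds.

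Suppose all graphs in the supports of $\mathcal G$ and $\mathcal H$ have the same degree sequence. Let $\mathcal X(\mathcal G)$ be the disjoint union of $\Sigma$ and $\ell$ independent samples from $\mathcal G$, labelled by a uniformly random bijection to $[n]$. Then the acceptance probabilities of any $p$-pass $K$-word algorithm on $\mathcal X(\mathcal G)$ and $\mathcal X(\mathcal H)$ differ by at most

$$\frac{CpK\log^2n}{\eta}\Big(\delta_q+\frac{p^2K}{q}\Big)+n^{-c}\quad\text{for every }q\ge1.\tag{a}$$

If $p=1$, they also differ by at most

$$\frac{CK}{\eta}\Big(\Delta_r+\frac{C^r}{r!}\Big)+n^{-c}\quad\text{for every }r\ge1.\tag{b}$$

The absence of a $\log n$ factor in (b) is what makes Theorem 1 possible.

**Scope.** The exponent $c$ is small, so Corollary 4 improves on [FMW26] in the order model but not in the exponent. Theorems 1 and 2 do not cover non-additive properties such as expansion. I also do not address the two-sided simulation question of [CFPS20] for unbounded degrees.

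### Idea of the proof

We change one component at a time, so we need its effect to precision $o(1/n)$. If the algorithm never singles out one of its edges, that effect depends only on the degree sequence. If it does, the rest of the run can be simulated by an exploration from that edge. The part of this exploration that stays inside a star again depends only on degrees. To leave a star the algorithm must remember a label, and the stars of $\Sigma$ compete for that memory.

Hybrids over components, with added noise, come from work on gap cycle counting [VY11, AN21, AS23]. The Hellinger tools are from [BJKS04]. Separating exposed edges from pseudorandom information follows the spirit of [GPW17, FMW26]. The role of edges arriving in increasing order is emphasized in [CKKP22].

## 2. Consequences of Theorem 5

**Padding.** Graphs whose numbers of vertices of each degree agree up to $\gamma k$ can be given a common degree sequence by adding star forests on $O(\gamma k)$ vertices. First add copies of $K_{1,j}$ to equalize the count of each degree $j\ge2$. Then add isolated edges to equalize the number of edges. Finally add isolated vertices.

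**Proof of Theorem 1.** A constant-query algorithm can be simulated from approximate frequencies of constant-radius balls. These can be estimated in constant space [MMPS17].

Conversely, suppose $K$ words suffice to estimate $f$ within $\varepsilon n$. Take $\eta=\varepsilon$. Choose $r$ large and $\gamma$ small in terms of $K,\varepsilon,d$. Let $G,H$ be $k$-vertex graphs with $\Delta_r\le\gamma$, and pad them to $G',H'$, which have $\Delta_r=O(\gamma)$.

Let $n\to\infty$. By (b), the algorithm cannot distinguish $\mathcal X(G')$ from $\mathcal X(H')$ with advantage $1/3$. Since $f(\mathcal X(G'))=\ell f(G')+O(\varepsilon n)$, it follows that $|f(G)-f(H)|=O(\varepsilon k)$.

The query algorithm therefore estimates the distribution of radius-$r$ balls within $\gamma/2$. It outputs $f$ of any $k$-vertex graph consistent with the estimate.

For testing, the distance to $\mathcal P$ is additive and vanishes on star forests. The same argument shows that a graph in $\mathcal P$ and a graph far from $\mathcal P$ have $\Delta_r>\gamma$. ∎

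**Proof of Theorem 2.** One pass answers one query, so (1) implies (2), which implies (3).

Assume (3), and let the query input have $k$ vertices. Estimate its degree counts within $\varepsilon k$. Fix a degree sequence to which every graph consistent with the estimate can be padded using $O(\varepsilon k)$ vertices.

Consider the two families of such padded graphs with $f\le a$ and with $f\ge a+C'\varepsilon k$, where $C'$ is a large constant. For testing, let $f$ be the distance to $\mathcal P$ and take $a=0$. Apply (a) with $\eta=\varepsilon$ and $n=\lceil(2k)^{1/c}\rceil$. Every pair of distributions on the two families has $\delta_q\ge\delta$, where $q$ and $1/\delta$ are polynomial in $p,K,\log n,1/\varepsilon$.

By the minimax theorem, one randomized explorer separates the acceptance probabilities of the two families by $\delta$. Repeating it $O(\delta^{-2})$ times distinguishes them.

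To run this explorer we must simulate the padding. The numbers of padding stars are affine functions of the input's degree counts. Estimating those counts within a small multiple of $\delta k$, using $O(\delta^{-2})$ samples, changes the acceptance probability by at most $\delta/10$. Finally, use $O(1/\varepsilon)$ thresholds $a$, with error reduction. ∎

**Proof of Corollary 3.** Let $L=\lfloor1/(20\varepsilon)\rfloor$ and $\eta=\varepsilon$. Let $G$ be two $L$-cycles and $H$ one $2L$-cycle. An estimator distinguishes $\mathcal X(G)$ from $\mathcal X(H)$. But $\Delta_r=0$ for $r=\lfloor L/2\rfloor-1$. By (b), either $K>n^c$ or $K=\Omega(\varepsilon\, r!/C^r)$. ∎

**Proof of Corollary 4.** Let $\mathcal G$ be a random bipartite $d$-regular graph. Let $\mathcal H$ be a random $d$-regular graph conditioned to have maximum cut at most $(\frac12+\frac\varepsilon2)|E|$. For large $d$ this event has probability $1-o(1)$, because the nontrivial eigenvalues are $O(\sqrt d)$ [F08].

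In either configuration model, an explorer finds a cycle with probability $O(q^2/k)$. Conditioning on events of constant probability preserves this bound. Views without a cycle are identical, so $\delta_q=O(q^2/k)$. Apply (a) with even $k\approx n^c$, $q\approx k^{1/3}$ and a small constant $\eta$. ∎

## 3. Conventions and tools

The rest of the paper proves Theorem 5. By averaging, assume the algorithm is deterministic. Extend its transitions arbitrarily to all edge sequences. Generate the order by giving each edge an independent uniform *time* in $[0,1]$.

Let $s=K\log_2n$, and let $N$ be the largest power of two not exceeding $n^{1/1000}$. The notation $\lesssim$ hides a factor $O\big((kpK\eta^{-1}\log n)^{O(1)}\big)$ with an absolute exponent. We choose $c$ so that all these factors are at most $\sqrt N$. A quantity is **negligible** if it is $\lesssim1/(nN)$.

Put $w=\lfloor\eta n/(4d^2)\rfloor$. The forest $\Sigma$ consists of:

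* $w$ copies of each of $K_{1,1},\dots,K_{1,d}$;
* $w$ disjoint *candidate* edges, each present independently with probability $\frac12$;
* a Poisson$(n/N)$ number of extra isolated edges, capped at $2n/N$;
* isolated vertices.

The first two items leave at least $\eta n/2$ vertices unused.

**Hellinger distance.** Write $h^2(P,Q)=\frac12\sum(\sqrt P-\sqrt Q)^2$. The function $h$ is a metric. Its square is jointly convex and does not increase under processing. For any event $E$,

$$P(E)\le2Q(E)+4h^2(P,Q).\tag1$$

Suppose disjoint time intervals are handled by players with independent randomness. The *transcript* records the states at the interval boundaries in all passes. Its probability is a product with one factor per player.

Let $P_A$ be its law when a set $A$ of labelled edges is inserted. If $A$ and $B$ go to different players, then $P_{A\cup B}P_\varnothing=P_AP_B$ pointwise. Hence

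$$h(P_{A\cup B},P_\varnothing)=h(P_A,P_B)\le h(P_A,P_\varnothing)+h(P_B,P_\varnothing).\tag2$$

**Cells.** Suppose each of $j$ edges has an independent uniform time in a specified dyadic interval of length $1/T$. Its *cell* is the largest dyadic subinterval containing its time and no other. The cells are disjoint. Given the cells, the times are independent and uniform in them. The shortest cell length $\lambda$ satisfies

$$\Pr[\lambda\le x]\le2j^2Tx.\tag3$$

In particular, $\mathbb E\min(1,A/\lambda)\lesssim AT$ when $j\lesssim1$ and $A\ge1/n$.

We also use the following bound, valid for $\xi_1,\dots,\xi_j\in[-1,1/j]$:

$$\Big|\prod_i(1+\xi_i)-1-\sum_i\xi_i\Big|\le3\sum_{i<i'}|\xi_i\xi_{i'}|.\tag4$$

**Lemma 6 (insertion).** Consider a stream with $J$ candidates, each present independently with probability $\frac12$, where $J$ is binomial or Poisson. Let $e$ be one more edge. Suppose these $J+1$ labelled, timed edges are exchangeable given $J$ and the rest of the stream.

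Let $\Pi$ be a randomized function of the stream with at most $2^b$ values. Given all labels and times, let $P_1,P_0$ be its laws with and without $e$. Then $\mathbb E\,h^2(P_1,P_0)\le b/\mathbb EJ$.

*Proof.* Treat $e$ as another candidate, and let $B_i$ be the presence bits. By independence, $\sum_iI(B_i;\Pi)\le b$. For a fair bit $B$, the squared Hellinger distance between the two conditional laws of $\Pi$ is at most $I(B;\Pi)$ [BJKS04]. Exchangeability gives the bound $b\,\mathbb E\frac1{J+1}\le b/\mathbb EJ$. ∎

**Lemma 7 (crude comparison).** Let a stream consist of fixed labelled, timed edges, at least $w/2$ candidates, and a graph $F$ with $j$ edges. Suppose $F$ and the candidates are vertex-disjoint and are labelled by a uniform injection into a fixed set. Give the candidates uniform times, and give the edges of $F$ uniform times in disjoint intervals of length at least $\lambda$.

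Then replacing $F$ by a $j$-edge matching changes the acceptance probability by $O(j^{O(1)}ps/(w\lambda))$.

*Proof.* Let $\gamma$ denote any bound of this form. Condition on the candidates' labels and times, and average over them at the end. Let $z_e$ be the label pair of $e$, and $P_z$ the transcript law.

By Lemma 6, convexity and (2), $\mathbb E\,h^2(P_z,P_\varnothing)\le\gamma$ whenever each $z_e$ is a uniform pair of available labels. This holds however the pairs are correlated.

Let $Q=\mathbb EP_z$ for independent pairs. The product form gives $P_z=Q\prod_e\chi_e$, where $\chi_e\ge0$ depends on the transcript and $z_e$, and has mean one over $z_e$. Both $Q$ and $Q\chi_e$ are mixtures of the $P_z$. Therefore $\mathbb E\,\mathbb E_Q(\sqrt{\chi_e}-1)^2\le\gamma$.

Put $\xi_e=\min(\chi_e-1,1/j)$. Then $\xi_e^2=O(1)(\sqrt{\chi_e}-1)^2$ and $\chi_e-1-\xi_e=O(j)(\sqrt{\chi_e}-1)^2$. By (4),

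$$\prod_e\chi_e\ge1+\sum_e(\chi_e-1)-O(j)\sum_e(\sqrt{\chi_e}-1)^2.$$

Average over $z$. The linear terms vanish, so $\mathbb EP_z$ is within total variation distance $\gamma$ of $Q$. This applies both to $F$ and to the matching. ∎

The next lemma is where memory is counted in words.

**Lemma 8 (counting).** For each of $n^{O(pK)}$ indices $g$, let $V_g$ count the successes in an adapted sequence of trials. Let $C_g$ be the sum of their conditional success probabilities. If $\mathbb E\max_gC_g\le1/N$, then $\mathbb E\max_gV_g=O(pK)$.

*Proof.* A trial $B$ with success probability $\alpha$ has $\mathbb EN^B\le e^{N\alpha}$. Thus $\mathbb E\exp(V_g\ln N-NC_g)\le1$. Sum over $g$ and use Jensen's inequality to get $\mathbb E\max_gV_g\le(O(pK\ln n)+1)/\ln N$. ∎

## 4. Reduction to one component

### Stray edges

Replace the extra isolated edges of $\Sigma$ by a Poisson$(n/N)$ number of **stray edges**, each an independent uniform pair from $[n]$. We claim this changes the acceptance probability by $\lesssim1/N$.

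Consider the unlabelled graph with all candidates present. Call a component containing a stray edge a *cluster*. Except with probability $O(1/N)$, there are at most $2n/N$ stray edges, no edge is repeated, and every cluster has fewer than $j=4000$ stray edges. For the last assertion, growing a cluster one stray edge at a time gives the union bound $n\big(4j(k+d)/N\big)^j$.

Condition on such a structure and on the presence bits of candidates in clusters. At least $w/2$ candidates are untouched. Process the clusters one at a time, moving their stray edges onto isolated vertices.

A cluster and its replacement have the same number of edges. Apply Lemma 7 to both, using cells with $T=1$. By (3), each step changes the acceptance probability by $\lesssim1/n$. The claim follows.

### The hybrid

Now change the $\ell$ samples from $\mathcal G$ to $\mathcal H$ one at a time. Let $\Gamma$ be the sample being changed, with $m\ge1$ edges. Let $R$ be the labelled, timed, non-stray edges outside $\Gamma$. Given $R$, the labels $x_v$ of $\Gamma$ form a uniform injection into a set of at least $\eta n/2$ labels.

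Write $a(\Gamma)$ for the acceptance probability. It suffices to prove

$$|\mathbb E_{\mathcal G}a-\mathbb E_{\mathcal H}a|\le O(k\Lambda/w)(\delta+\tau)+\text{negligible}.\tag5$$

Here $(\Lambda,\delta,\tau)$ is $(pK\log^2n,\ \delta_q,\ p^2K/q)$ for (a), and $(K,\ \Delta_r,\ C^r/r!)$ for (b).

Call a quantity *degree-determined* if it depends on $\Gamma$ only through its degree sequence. Such quantities cancel exactly in (5).

### Patterns of times

Divide $[0,1]$ into $N$ equal *coarse windows* and $N^{10}$ equal *fine windows*. There are four cases for the edges of $\Gamma$.

* **A.** All lie in different fine windows.
* **B.** Two adjacent edges share a fine window, and no other pair shares a coarse window.
* **B′.** As in B, but the two edges are vertex-disjoint.
* **C.** Anything else.

Their probabilities are degree-determined. Cases B and B′ have probability $\lesssim N^{-10}$, and C has probability $\lesssim N^{-11}$.

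In case C, condition on the fine windows and apply Lemma 7 to the cells. Replacing $\Gamma$ by a matching costs $\lesssim N^{10}/n$. So the contribution of C is degree-determined up to a negligible error.

In case B′, condition on the coarse windows and use them as the intervals. We first bound the effect of inserting the close pair on a $b$-bit transcript. Treat both edges as candidates, and condition on the unordered collection of candidates in their coarse window. The pair is then uniform among pairs sharing a fine window. Except with exponentially small probability, each fine window has $\Theta(w/N^{10})$ candidates.

For presence bits $B_1,B_2$, the squared Hellinger distance between "both present" and "both absent" is at most $2I(B_1B_2;\Pi)$. To see this, condition on $B_1\oplus B_2$. These informations sum to at most $b$ over disjoint pairs. Averaging over random pairings within the fine windows bounds the expected squared distance by $O(bN/w)$.

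The proof of Lemma 7 now applies with the close pair as a single input, since its labels have the same law in $\Gamma$ and in a matching. The replacement costs $\lesssim N/n$. So B′ also contributes a degree-determined quantity up to a negligible error.

## 5. Heavy blocks

Cases A and B remain. In case A, *window* means fine window, and each edge is a *block*. In case B, *window* means coarse window, the close two-edge path is one block, and every other edge is a block. In both cases the blocks occupy uniformly random distinct windows.

Put $\sigma=N^{11}/n$ and use these parameters:

| Case | $\kappa$ | $\theta$ | $\rho=\kappa/\theta^3$ |
|---|---|---|---|
| A | $N^{11}/n$ | $N^{-12}$ | $N^{47}/n$ |
| B | $N^{2}/n$ | $N^{-2}$ | $N^{8}/n$ |

In both cases, $\sigma\theta$ times the probability of the case is negligible.

Fix $R$ and the windows of the blocks. Regard every window as a player. Its private randomness consists of its stray edges and the times of its block, if it has one. Its *history* $g$ lists the states with which the algorithm has entered and left it so far.

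For window $t$, let $P_t(\cdot\mid g)$ be the law of the next outgoing state when no block is inserted. Let $P_t(\cdot\mid g,z)$ be this law when a block with labels $z$ is inserted. These kernels depend on $R$ only through its edges in window $t$.

Let $\phi_t(g,z)$ be the product of the ratios of these kernels along $g$. It is finite because stray edges can imitate any block. When it is zero, set $P_t(\cdot\mid g,z)=P_t(\cdot\mid g)$.

Write $\phi_j$ for the ratio belonging to block $j$, and $P_\varnothing$ for the transcript law with no blocks. Every transcript prefix $\pi$ satisfies

$$\Pr[\pi\mid\text{labels}]=P_\varnothing(\pi)\prod_j\phi_j.\tag6$$

A block becomes **heavy** when its ratio first exceeds $1+1/m$. Define $\psi=\phi$ before that moment and $\psi=0$ from then on.

A label pair $z$ is **exposed** at $(t,g)$ if, at some prefix of $g$, either $|\phi_t-1|>\theta$ or the two kernels have total variation distance greater than $\theta$. A heavy edge is exposed.

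Let $S_t(g)$ be the set of exposed pairs if their density among all pairs is at most $\rho$. Otherwise let $S_t(g)=\varnothing$.

A *strategy* for a window chooses each incoming state, possibly at random, from the window's history.

**Lemma 9.** For every $R$, every strategy, and random labels $z$ unknown to the strategy:

1. an inserted edge becomes heavy with probability $\lesssim\kappa$;
2. with no block inserted, $\mathbb E(\psi-1)^2\lesssim\kappa$ at the end;
3. with no block inserted, $z$ is ever exposed with probability $\lesssim\kappa/\theta^2$.

The pair $z$ may be uniform over all pairs or over the pairs available to $\Gamma$. Parts 1 and 2 hold for the two-edge block with $\sigma$ in place of $\kappa$.

*Proof.* Generate the stray edges from Poisson$(2n/N)$ candidates, each kept with probability $\frac12$. By Lemma 6 and convexity, the two laws of the history satisfy $\mathbb E_zh^2\lesssim\kappa$. Restricting to available labels costs a factor $O(\eta^{-2})$. For the two-edge block, apply this argument to its two cells. Then (2), (3) and convexity give $\mathbb E_zh^2\lesssim\sigma$.

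At any stopping time, $\mathbb E_\varnothing(\sqrt\phi-1)^2\le2h^2$. Stop when the block becomes heavy. On that event $\phi\lesssim(\sqrt\phi-1)^2$, which proves part 1. In all cases $(\psi-1)^2\lesssim(\sqrt\phi-1)^2$ at this stopping time, which proves part 2.

For part 3, stopping when $|\phi-1|>\theta$ handles the first kind of exposure. For the second, stop just after the first output whose kernels differ by more than $\theta$. Suppose the preceding history has probabilities $P$ and $Q$ with and without the block. Let $\alpha=1-h^2$ for the two kernels, so that $1-\alpha^2\ge\theta^2$. This history contributes

$$\tfrac12(P+Q)-\alpha\sqrt{PQ}\ \ge\ \tfrac12Q(1-\alpha^2)\ \ge\ \tfrac12Q\theta^2$$

to the squared distance. Sum over these histories. ∎

**Product rule.** Suppose several windows are run together, each producing outputs from a kernel that depends only on its own history. For nonnegative functions $f_t$ of their histories,

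$$\mathbb E\prod_tf_t\le\prod_t\sup_{\text{strategies}}\mathbb Ef_t.\tag7$$

Indeed, let $M_t(g)$ be the largest conditional expectation of $f_t$ attainable from $g$. Then $\prod_tM_t$ is a supermartingale.

Call the first block to become heavy the **seed**. Split the acceptance probability as $A_0+\sum_iA_i$, where $A_0$ covers runs with no seed and $A_i$ covers runs with seed $i$.

**Lemma 10.** After averaging over windows, the contribution of $A_0$ to $a(\Gamma)$ is degree-determined up to a negligible error.

*Proof.* Put $\xi_j=\psi_j-1\in[-1,1/m]$. By (6),

$$A_0=\mathbb E_\varnothing\Big[\mathbf 1_{\rm accept}\ \mathbb E_{\rm labels}\prod_j(1+\xi_j)\Big].$$

In case B, use (4). The constant and linear terms depend only on $m$. By Cauchy–Schwarz and Lemma 9, the remainder is $\lesssim\sqrt{\kappa\sigma}=N^{6.5}/n$. This is negligible after multiplication by $\Pr[\mathrm B]$.

In case A, expand the product over edge sets. Call a set *good* if it has at most two edges or is a star. The averaged term of a set depends only on its isomorphism type. The number of good sets of each type is degree-determined.

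Order the edges, and group the other sets by their shortest initial segment that is not good. There are $\lesssim1$ such segments, and each contains three edges with no common vertex. The sum over all extensions of a segment is at most $3|\xi_1\xi_2\xi_3|$ in absolute value, for those three edges.

Each label occurs in at most two of these factors. Replacing distinct labels by independent ones costs at most a factor of 2. Repeated Cauchy–Schwarz then gives

$$\mathbb E_{\rm labels}|\xi_1\xi_2\xi_3|\le2\|\xi_1\|_2\|\xi_2\|_2\|\xi_3\|_2.$$

By Jensen's inequality, (7) applied to the squared norms, and Lemma 9, the expectation is $\lesssim\kappa^{3/2}$. This is negligible. ∎

By (6), $A_i$ can be computed by the following **exact experiment**. Sample all labels, and run with only block $i$ inserted. If it never becomes heavy, the payoff is zero. Otherwise, at that *seed moment*, assign the weight $\prod_{j\ne i}\psi_j\le3$. Continue with every block using its true kernel. The payoff is the weight if the algorithm accepts, and zero otherwise.

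In case B, single-edge seeds therefore contribute $\lesssim\kappa\Pr[\mathrm B]$, which is negligible. We call the remaining possible seeds **roots**: each edge in case A, and the two-edge block in case B.

## 6. After the seed, the run is a local exploration

Fix a root and a subgraph $\Gamma'\subseteq\Gamma$ containing it. The **lazy process on $\Gamma'$** agrees with the exact experiment until the seed moment, when the root becomes *active*. It then follows these rules.

* Each inactive edge $f$ is *checked* at the seed moment, and afterwards whenever its window is about to produce an output. It is *hit* if its label pair lies in $S_t(g)$ for its window's current history.
* An edge of $\Gamma'$ becomes active if it is hit and touches a block that was active before the check.
* The weight $W\le3$ is the product of the values $\psi_j$ at the seed moment, over the non-root edges activated then.
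* Windows with an active block use $P_t(\cdot\mid g,z)$. All other windows use $P_t(\cdot\mid g)$.

Set $W=0$ if there is no seed, and put $L(\Gamma')=W\mathbf 1_{\rm accept}$. Couple the processes for different $\Gamma'$ by using the same labels, windows, and uniform random number at each step. Edges outside $\Gamma'$ can be hit but never become active.

**Lemma 11.** Let $\Phi\in[0,1]$ be any function of the labels and transcript. Then $\mathbb E[W\Phi]$ in the lazy process differs by $\lesssim\sigma\theta$ from $\mathbb E[\mathbf 1_{\text{the root is the seed}}\Phi]$ in the real run with $\Gamma'$ inserted.

*Proof.* Compare with the exact experiment on $\Gamma'$. A seed occurs with probability $\lesssim\sigma$. Call the lazy run *bad* if an edge of $\Gamma'$ is exposed at a check but stays inactive.

If the run is not bad, every omitted weight factor is $1\pm\theta$, so the weights differ by $O(m\theta)$. Until it becomes bad, each output of an inactive block's window can be coupled to its true kernel with error at most $\theta$. There are at most $pm$ such outputs. These errors total $\lesssim\sigma\theta$.

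An edge $f$ can make the run bad in two ways.

First, the exposed pairs in its window may have density greater than $\rho$ while $f$ is inactive. By Lemma 9 and Markov's inequality, this has probability $\lesssim\kappa/(\theta^2\rho)=\theta$ under every strategy. Until the seed moment, only the root's window uses the root's labels. Average those labels out and append the indicator of heaviness to that window's outputs. Then (7) applies, and a seed and this event both occur with probability $\lesssim\sigma\theta$.

Second, $f$ may be hit while touching no active block. Consider the process in which neither $f$ nor any edge touching it can activate. It agrees with our process up to that check and never uses the labels of $f$. So this event has probability $\lesssim\sigma\rho\le\sigma\theta$. ∎

We may thus replace $A_i$ by $\mathbb EL(\Gamma)$. Next we subtract the degree-determined part.

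In case A, let the root be $uv$, and let $\Gamma_u,\Gamma_v$ be the stars of all edges at $u$ and at $v$. Define

$$Y=\begin{cases}L(\Gamma)-L(\Gamma_u)-L(\Gamma_v)+L(\text{root})&\text{in case A},\\ L(\Gamma)-L(\text{root})&\text{in case B}.\end{cases}$$

The expectation of $L(\Gamma_u)$ depends only on $\deg u$. Hence, up to degree-determined and negligible terms,

$$a(\Gamma)=\Pr[\mathrm A]\sum_{\text{edges}}\mathbb EY+p_B\sum_{\text{two-edge paths}}\mathbb EY.\tag8$$

Here $p_B\le N^{-10}$ is the probability of case B for one specified adjacent pair.

## 7. The exploration rarely leaves a star

The **core** of a root consists of all edges incident to vertices at distance at most one from it. There are $O(1)$ isomorphism types of rooted cores. Let $\omega$ comprise $R$, the labels and windows on the core, and the random numbers driving the lazy processes. From now on we also average over $R$.

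**Lemma 12.** There is a bound $Z\ge|Y|$ that depends only on the core and $\omega$. It satisfies $\mathbb EZ=O(\Lambda/w)$ in case A and $p_B\,\mathbb EZ=O(pK/w)$ in case B.

The proof occupies this section. We repeatedly use one observation. When a single star is inserted with independent uniform times, it is exchangeable with its $w$ copies in $\Sigma$. So a symmetrically defined event holds for it with probability equal to the expected number of such stars satisfying the event, divided by $w+1$.

We bound these counts with Lemma 8, revealing labels one at a time. Each new label takes any given value with probability $\lesssim1/n$, because $\Omega(\eta n)$ isolated vertices remain unrevealed. A window has $n^{O(pK)}$ possible histories. Dropping the conditioning that core blocks have distinct windows costs at most a factor of 2.

### 7.1 Case B

Let $Z=3$ if some edge touching the root is hit in the process on the root alone, and $Z=0$ otherwise. Then $|Y|\le Z$.

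Fix such an edge $f$, with coarse window $t$. Give the root's two edges independent uniform times. It suffices to bound the probability that they share a fine window outside $t$ and that the pair of $f$ lies in $S_t(g')$ for some prefix $g'$ of the final history.

Define the same event for each copy of $K_{1,2}$. If $f$ has an endpoint outside the root, give each copy its own isolated vertex to play that role. Condition on all times and on the labelled edges in $t$.

For each possible history, every close path outside $t$ is a trial with success probability $\lesssim\rho$. The expected number of close paths is at most $n/N^{10}$, and $\rho n/N^{10}=N^{-2}$. Lemma 8 and exchangeability give the bound $O(pK/w)$.

### 7.2 Case A: double hits and escapes

A *double hit* occurs if, in the process on the root $uv$ alone, an edge at $u$ and an edge at $v$ are both hit.

The process on $\Gamma_u$ *escapes* if, when at least two edges are already active, an edge outside $\Gamma_u$ that touches an active edge is hit. Define escapes for $\Gamma_v$ likewise.

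Suppose no edge at $v$ is hit in the process on the root. Then $L(\Gamma_v)=L(\text{root})$. The processes on $\Gamma$ and $\Gamma_u$ have the same weight, and they agree until an escape. Writing $W_u,W_v$ for the weights of the star processes, we may therefore take

$$Z=6\cdot\mathbf 1_{\text{double hit}}+W_u\mathbf 1_{\Gamma_u\text{ escapes}}+W_v\mathbf 1_{\Gamma_v\text{ escapes}}.$$

Put $\beta=N^{-50}$. A label is **hot** at $(t,g)$ if it belongs to at least $\beta n$ pairs of $S_t(g)$. There are at most $\rho n/\beta=N^{97}$ hot labels. We need two facts.

**(U) Unused labels.** Suppose a process never uses $x_{y'}$. Then the probability that $yy'$ is hit while $x_y$ is not hot is $\lesssim\sigma\beta$, which is negligible. To see this, reveal $x_{y'}$ after the run.

**(P) Predicted pairs.** Condition on the labels and windows of the core outside the root. Condition also on a set $\mathcal T$ of windows and the non-stray edges in them. Suppose these data determine $n^{O(pK)}$ sets $\mathcal Q_g$, each of $\lesssim N^{244}$ pairs, and that the transcript selects one of them. In the run with only the root inserted, the root lies outside $\mathcal T$ and has its pair in the selected set with probability $O(pK/w)$.

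Indeed, for each $g$, each of the $w+1$ isolated edges outside $\mathcal T$ is a trial with success probability $\lesssim N^{244}/n^2$. Apply Lemma 8.

**Double hits.** Fix the two edges, with windows $t_1,t_2$. By (U), we may assume that $x_u$ is hot at some point in $t_1$ and $x_v$ is hot at some point in $t_2$. For given histories there are $\lesssim N^{194}$ such pairs. By (P) with $\mathcal T=\{t_1,t_2\}$, the probability is $O(pK/w)$.

**Escapes.** Suppose $\Gamma_u$ escapes through $f=yy'$ at $(t,g)$, where $e=uy$ is active.

If $uy'$ is not an active edge, remove it from $\Gamma_u$ when it exists. The resulting process agrees with ours so far and does not use $x_{y'}$. By (U), we may assume $x_y$ is hot.

If $uy'$ is active, name the two leaves so that $uy'$ has the earlier window. If $x_{y'}$ is hot, use $uy'$ as $e$ instead.

Define $D(e,t,g)$ as the set of labels that are either hot, or paired in $S_t(g)$ with the non-hot leaf label of a star edge earlier than $e$. Then $|D|\lesssim\beta n$. Up to negligible probability, every escape gives the following event:

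> **(E)** The leaf label of an active edge $e$ lies in $D(e,t,g)$, and another edge $e_1$ of the star is active, hence exposed.

There are $O(1)$ choices of $e,e_1,f$. After dropping the references to activity and keeping exposure, (E) depends only on $R$, the labels, windows and transcript. By Lemma 11, its weighted probability is at most its probability in the real run with the star inserted, plus a negligible term.

In the real run on the star, or on any substar,

$$\Pr[e_1\text{ is exposed}]\lesssim\kappa/\theta^2=N^{35}/n.\tag9$$

This holds with no blocks inserted by Lemma 9. Inserting the star changes the transcript law by $\lesssim\kappa$ in expected $h^2$, by (2) and the proof of Lemma 9. Now use (1).

### 7.3 Escapes with any number of passes

Compare the real run with the run in which $e$ is deleted. In the latter, the leaf label of $e$ is unused. By (9), the event (E) then has probability $\lesssim\beta N^{35}/n$, which is negligible.

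Give $f$ a uniform time, without inserting it. Form cells with $T=1$ for $f$ and the star edges. These times lie in distinct fine windows, so the cells are unions of fine windows.

Condition on the cells, all labels, the stray edges, and all times other than those of the star and $f$. Only the candidates' presence bits and the times within cells remain random. By Lemma 6 and (2), the transcripts at the cell boundaries in the two runs satisfy

$$\mathbb E\,h^2=O\big(ps/(w\lambda)\big).$$

The event (E) is determined by this transcript and the randomness outside the cell of $e$, since that cell avoids the windows of $e_1$ and $f$. Given the transcript, this outside randomness has the same law in both runs, by the product form. So (1) applies to (E).

Since $\lambda\ge N^{-10}$, (3) gives $\mathbb E[1/\lambda]=O(\log n)$. The escape terms are therefore $O(ps\log n/w)$. This proves Lemma 12 with $\Lambda=pK\log^2n$.

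### 7.4 Escapes in one pass

For $p=1$ we improve this to $O(K/w)$. There are three possibilities at the escape.

**(i) Some active edge is earlier than $e$.** Choose it as $e_1$, and pass to the real run as above. Among the $w+1$ exchangeable stars, consider those whose edges lie in distinct windows other than $t$.

*Mark* an edge of such a star if its pair is exposed in its window, where the kernels are computed from the other non-stray edges of that window. For the inserted star, marked means exposed. By (9) and exchangeability, the expected number of marks is $\lesssim N^{35}$.

Condition on all times, the stray edges, and the labelled edges in $t$. Reveal the other labels in time order. With one pass, the marks in a window are known once that window has been revealed.

Fix a possible history $g$ of $t$. Every star edge $e'$ that follows a marked edge of its own star is a trial, which succeeds if its leaf label lies in $D(e',t,g)$. That label is new, so the success probability is $\lesssim\beta$. Since $\beta N^{35}=N^{-15}$, Lemma 8 gives the bound $O(K/w)$.

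In the other two possibilities, $e$ is the earliest active edge. By the discussion preceding (E), its leaf label is hot.

**(ii) $e$ is not the root.** Then its window was passed before the seed moment. Its leaf label can affect the weight but not the transcript. The probability that a seed occurs and this label is hot is $\lesssim\sigma N^{97}/n$, which is negligible.

**(iii) $e$ is the root $uv$.** Let $e_1$ be the first other edge to become active. Its window $t_1$ comes after the root's window and before $t$. Until $t_1$, the run agrees with the process on the root alone. Let $\mu$ be the state entering $t_1$. By (U), we may assume $x_u$ is hot at $(t_1,\mu)$.

Let $\mathcal T$ consist of $t_1$ and all later windows, and condition as in (P). From $t_1$ onward, the law of the lazy process depends only on $\mu$ and $x_u$. It does not otherwise use $x_v$ or the earlier part of $R$.

Let $\mathcal Q_\mu$ consist of the pairs $\{x,x'\}$ such that:

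* $x$ is hot at $(t_1,\mu)$;
* in the continuation with $x_u=x$, the label $x'$ is hot on entering $t$ with probability at least $\beta$.

Then $|\mathcal Q_\mu|\le N^{97}\cdot N^{97}/\beta=N^{244}$. Escapes of this kind with $\{x_u,x_v\}\notin\mathcal Q_\mu$ have probability $\lesssim\sigma\beta$, which is negligible. The others have probability $O(K/w)$ by (P).

This completes the proof of Lemma 12. ∎

## 8. Proof of Theorem 5

Fix a core type and $\omega$ with $Z>0$. We construct an explorer that evaluates $Y/Z\in[-1,1]$.

From its random start, the explorer selects a root by rejection sampling, so that each root is chosen with the same probability $\Theta(1/k)$. It checks the core type and, if it matches, installs the labels and windows specified by $\omega$. If no root is selected or the type differs, it outputs zero.

It then simulates the lazy processes. Whenever an edge becomes active, it queries both endpoints. Newly discovered vertices and edges receive uniformly random unused labels and windows. This is an exact simulation, using $O(1)$ queries plus two per activation.

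We show that truncating the explorer fails with probability $O(\tau+1/n)$, for every fixed $\omega$.

**One pass.** Each edge activated after the seed moment touches an edge activated earlier. To leave the radius-$r$ ball, the process needs a chain of $r-O(1)$ adjacent non-core edges that starts next to the core and has increasing windows. There are $O(1)^r$ such chains. Their windows are in uniformly random order, so the probability is at most $C^r/r!$.

**Any number of passes.** We first claim that, except with probability $1/n$ over the remaining labels, every set $S_t(g)$ contains the pairs of only $O(pK)$ edges of $\Gamma$.

Any $2dj+O(1)$ edges contain a $j$-edge matching avoiding the core. For fixed $(t,g)$, some such matching lies in $S_t(g)$ with probability at most $O(m\rho/\eta^2)^j\le n^{-j/2}$. A union bound over the $n^{O(pK)}$ choices of $(t,g)$ proves the claim.

Fix such labels, and let $T$ be the number of windows. When a window $t$ is about to produce an output, call an inactive edge $f$ *tested* if it touches an active block and its pair lies in $S_t(g)$. This definition ignores the actual window of $f$. There are $O(p^2KT)$ tests in total.

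Fix a non-core edge $f$ and the windows of all other edges. In the run where $f$ never activates, let $n_f$ be the number of distinct unoccupied windows at which it is tested. Its true window is uniform among at least $T/2$ unoccupied windows. It activates exactly when a test first falls on that window, and the two runs agree until then. Thus

$$\Pr[f\text{ activates}]\le 2n_f/T,\qquad\mathbb E[\text{number of tests of }f]\ge n_f/2.$$

Summing over $f$, the expected number of activations is $O(p^2K)$. By Markov's inequality, the explorer exceeds $q$ queries with probability $O(p^2K/q+1/n)$.

**Conclusion.** Let the truncated explorer accept with probability $(1+\text{output})/2$, with output zero on truncation. Its advantage is at most $\delta_q$ in case (a) and $\Delta_r$ in case (b).

So, for the fixed core type and $\omega$, the expected sums of $Y$ over roots of that type differ between $\mathcal G$ and $\mathcal H$ by

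$$O\big(kZ(\delta+\tau+1/n)\big).$$

Average over $\omega$, sum over the $O(1)$ core types, and apply Lemma 12 and (8). This proves (5).

Finally, sum (5) over the $\ell\le n/k$ hybrid steps. Since $n/w=O(1/\eta)$, the main terms are those of (a) and (b). The negligible terms and the cost of introducing stray edges total $\lesssim1/N$, and hence at most $n^{-c}$. ∎
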